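\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title{The $\Lambda(2)$-set problem and its variant in Orlicz spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
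\subjclass{43A46 (primary), 46B09, 46E30 (secondary)}

\begin{abstract}
We construct a $\Lambda(2)$-set of integers which is not a $\Lambda(2+\epsilon)$-set for any $\epsilon>0$. More generally, for a class of Young functions $\Phi_1$ which contains $u^2\log^\alpha(e+u)$ for every $\alpha\ge0$, we construct a $\Lambda(\Phi_1)$-set which is $\Lambda(\Phi_2)$ only when $\Phi_2=O(\Phi_1)$ at infinity. This extends theorems of Bourgain and Ryou to the endpoint index $2$. We also show that the union of two $\Lambda(2)$-sets need not be a $\Lambda(2)$-set.
\end{abstract}
\maketitle

\section{Introduction}

Let $\bT=\bR/\bZ$. A set $S\subset\bZ$ is a \textit{$\Lambda(p)$-set} if, for some (equivalently, every) $0<q<p$, all trigonometric polynomials $f$ with spectrum in $S$ satisfy
\[ \norm{f}_{L^p(\bT)}\le C\norm{f}_{L^q(\bT)}. \]
The $\Lambda(p)$-set problem of Rudin \cite{Rud} asks for a $\Lambda(p)$-set which is not $\Lambda(p+\epsilon)$ for any $\epsilon>0$. Rudin found such sets for $p=4,6,8,\dots$, and Bourgain \cite{Bou89} proved that they exist for all $p>2$; see also \cite{Tal,BIK1}. Bachelis and Ebenstein \cite{BE} proved that they do not exist for $1\le p<2$. The case $p=2$ is not covered by these results and, as far as we know, has remained open. See \cite{Bou01} for a survey.

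Ryou \cite{Ryo} refined Bourgain's theorem by using Orlicz norms. By a \textit{nice Young function} we mean a convex function $\Phi:[0,\infty)\to[0,\infty)$ which vanishes exactly at $0$, and for which $\Phi(u)/u$ tends to $0$ at $0$ and to $\infty$ at $\infty$. We write $\Phi\in\Delta_2$ if $\Phi(2u)\le C\Phi(u)$ for large $u$, and we put
\[ \norm f_\Phi=\inf\Big\{k>0:\int\Phi(|f|/k)\,d\mu\le1\Big\}. \]
Here $\mu$ is the Haar probability measure. The cardinality of $A$ is $|A|$. The notation $X\lesssim Y$ means $X\le CY$, where $C$ may depend on the Young functions under discussion and on parameters written as subscripts. If $X\lesssim Y\lesssim X$, we write $X\approx Y$.

\begin{defn}
A set $S\subset\bZ$ is a \textit{$\Lambda(\Phi)$-set} if $\norm f_\Phi\lesssim\norm f_1$ for all trigonometric polynomials $f$ with spectrum in $S$.
\end{defn}

By \cite[Theorem 3.1]{Ryo}, this agrees with Ryou's definition when the lower Matuszewska--Orlicz index $\alpha^\infty_\Phi$ exceeds $1$. The main theorem of \cite{Ryo}, for subsets of $\bZ$, reads as follows.

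\begin{thm}[{\cite[Theorem 1.6]{Ryo}}]\label{Ryou}
Let $\Phi_1\in\Delta_2$ be a nice Young function with $\alpha^\infty_{\Phi_1}>2$. Some $\Lambda(\Phi_1)$-set fails to be $\Lambda(\Phi_2)$ for every nice Young function $\Phi_2\in\Delta_2$ with
\begin{equation}\label{sup}
\sup_{u\ge1}\Phi_2(u)/\Phi_1(u)=\infty .
\end{equation}
\end{thm}

The index condition forces $\Phi_1(u)\gtrsim u^{2+\epsilon}$ at infinity. At index $2$, the known selection theorems have unbounded constants. For $\Phi(u)\approx u^2\log^\alpha u$ with $\alpha>0$, Burstein \cite{Bur}, improving work of Limonova, found subsets of $\{1,\dots,N\}$ of size about $N/\log^{\alpha+1}N$ on which $\norm f_\Phi\lesssim(\log\log N)^{\alpha/2}\norm f_2$. He also showed that independent selection from an interval at such densities cannot avoid this loss. For proportional subsets of bounded orthonormal systems, Burstein, Iosevich and Krause \cite{BIK2} compare the $L^1$ and $L^2$ norms up to a factor $\sqrt{\log N\log\log N}$.

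We obtain bounded constants at index $2$ by selecting from a different set. Our main result is the following.

\begin{thm}\label{M1}
Let $\varphi:[0,\infty)\to[1,\infty)$ be nondecreasing with $\varphi(u^2)\lesssim\varphi(u)$. Let $\Phi_1$ be a nice Young function with $\Phi_1(u)\approx u^2\varphi(u)$ for $u\ge1$. Then there is a $\Lambda(\Phi_1)$-set which is not a $\Lambda(\Phi_2)$-set for any nice Young function $\Phi_2$ satisfying \eqref{sup}.

In particular, there is a $\Lambda(2)$-set which is not a $\Lambda(2+\epsilon)$-set for any $\epsilon>0$.
\end{thm}

If the supremum in \eqref{sup} is replaced by a limit, neither slow growth nor an index condition is needed.

\begin{thm}\label{M2}
Let $\Phi_1\in\Delta_2$ be a nice Young function such that $\Phi_1(u)/u^2$ is nondecreasing for large $u$. Then there is a $\Lambda(\Phi_1)$-set which is not a $\Lambda(\Phi_2)$-set for any nice Young function $\Phi_2$ with $\lim_{u\to\infty}\Phi_2(u)/\Phi_1(u)=\infty$.
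\end{thm}

For $p>2$, the class of $\Lambda(p)$-sets is closed under finite unions \cite{Rud}. This fails for every other $p$.

\begin{thm}\label{M3}
There is a finite union of $\Lambda(2)$-sets which is not a $\Lambda(p)$-set for any $p>0$. Consequently, for each $0<p\le2$ there are two $\Lambda(p)$-sets whose union is not a $\Lambda(p)$-set.
\end{thm}

All three theorems rest on a statement about finite sets. Let $P_E$ be the Fourier projection onto $E$. A \textit{random subset of density $\eta$} contains each point independently with probability $\eta$. A \textit{block} is an interval $[3\cdot2^m,4\cdot 2^m)$ with $m\in\mathbb N$.

\begin{thm}\label{M4}
There is an absolute constant $C_*\ge1$ with the following property. For all large $n$ there are sets $T_n\subset\bZ$, lying in distinct blocks, with $|T_n|\le e^{C_*n}$, and functions $g_n$ on $\bT$ with $|g_n|=\one_{A_n}$ and $0<\mu(A_n)\le2^{-n/2}$, such that the following hold as $n\to\infty$.

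(1) $\norm{g_n-P_{T_n}g_n}_2=o(\norm{g_n}_2)$.

(2) Fix $\beta\ge1$, let $n^{-\beta}\le\eta\le1$, and let $S$ be a random subset of $T_n$ of density $\eta$. With probability $1-o(1)$, we have $\norm{P_Sg_n}_2^2\ge\frac\eta2\norm{g_n}_2^2$, and every $f$ with spectrum in $S$ is a sum $f'+f''$ of polynomials with spectrum in $T_n$ such that
\begin{equation}\label{decomp}
\norm{f'}_4\lesssim_\beta\norm f_2,\qquad \norm{f''}_2\le C_*\sqrt\eta\,\norm f_2 .
\end{equation}
\end{thm}

Thus a polynomial with spectrum in $S$ can put a proportion about $\eta$ of its $L^2$ mass on a very small set, but it cannot put much more there.

\begin{remark}
(1) The set $T_n$ comes from the large spectrum of a random measure on $\bT^n$. The construction of $g_n$ adapts the use of Hamming balls as test sets in Cayley graphs \cite{FT,NS}, and was suggested by the nearly orthogonal vectors of Alon and Szegedy \cite{AS}. The random Riesz product in Section \ref{sec3} was suggested by an inequality of Samorodnitsky \cite{Sam}. Proposition \ref{small} uses the idea of Arora, Barak and Steurer \cite{ABS} that many large eigenvalues force a small non-expanding set. Section \ref{sec4} is a dense model argument in the spirit of \cite{GT,CG}, combined with Maurey's empirical method. We prove all that we need of these ideas.

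(2) The sets in Theorem \ref{Ryou} have about $\Phi_1^{-1}(N)^2$ elements in $[-N,N]$. This is impossible in Theorem \ref{M1}. Indeed, $\Lambda(p)$-sets do not contain parallelepipeds of arbitrarily large dimension \cite{FP,Har}, so they have $O(N^{1-c})$ elements in $[-N,N]$.

(3) We do not know whether Theorem \ref{M2} always holds under \eqref{sup}. We also do not decide whether every $\Lambda(1)$-set is a $\Lambda(2)$-set.
\end{remark}

\begin{ex}
Let $\varphi=1$. The $\Lambda(2)$-set given by Theorem \ref{M1} is not $\Lambda(\Phi)$ for any $\Phi$ with $\Phi(u)/u^2\to\infty$. By the criterion of de la Vall\'ee Poussin, the functions $|f|^2$, where $f$ has spectrum in this set and $\norm f_2\le1$, are not uniformly integrable. In the terminology of \cite{Fou}, this $\Lambda(2)$-set is not uniformizable.
\end{ex}

\begin{ex}
Let $\Phi_\alpha(u)\approx u^2\log^\alpha(e+u)$ with $\alpha\ge0$. Theorem \ref{M1} gives a $\Lambda(\Phi_\alpha)$-set which is not $\Lambda(\Phi_{\alpha'})$ for any $\alpha'>\alpha$. Together with Theorem \ref{Ryou}, this covers all Zygmund spaces $L^p(\log L)^\alpha$, $p<\infty$, contained in $L^2$.
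\end{ex}

Section \ref{sec2} collects standard tools. In Section \ref{sec3} we construct a set $T\subset\bZ^n$ and prove an $L^4$ estimate for its small subsets. In Section \ref{sec4} we prove \eqref{decomp} for random subsets of $T$. In Section \ref{sec5} we pass to $\bZ$ and prove Theorems \ref{M1}--\ref{M4}.

\section{Preliminaries}\label{sec2}

Put $e(\xi)=e^{2\pi i\xi}$. For a finitely supported $u:\bZ^n\to\mathbb C$, let
\[ f_u(\xi)=\sum_xu(x)e(x\cdot\xi),\qquad \tilde u(x)=\overline{u(-x)} . \]
Norms and inner products of sequences use counting measure. The \textit{rank} of a subset of $\bZ^n$ is the dimension of its real linear span.

We use Hoeffding's inequality: independent real variables $X_i$ with mean zero and $|X_i|\le c_i$ satisfy $\bP(\sum X_i\ge y)\le\exp(-y^2/(2\sum c_i^2))$ for $y>0$. By Jensen's inequality, if $\mu(B)\le\tau\le1$, then
\begin{equation}\label{jensen}
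\int_B|f|\,d\mu\le\tau\,\Phi^{-1}(1/\tau)\norm f_\Phi .
\end{equation}

\begin{lem}\label{LP}
Let $\Phi\in\Delta_2$ be a nice Young function with $\Phi(u)/u^2$ nondecreasing for large $u$. If the polynomials $f_j$ have spectra in distinct blocks, then $\norm{\sum f_j}_\Phi^2\lesssim\sum\norm{f_j}_\Phi^2$.
\end{lem}

\begin{proof}
We have $4\Phi(u)\le\Phi(2u)\le C\Phi(u)$ for large $u$. Hence the Littlewood--Paley inequality
\[ \Big\|\sum f_j\Big\|_\Phi\lesssim\Big\|\Big(\sum|f_j|^2\Big)^{1/2}\Big\|_\Phi \]
holds; see \cite[Lemma 5.5]{Ryo}. At infinity, $\Phi(\sqrt u)$ is comparable to a primitive of the nondecreasing function $\Phi(\sqrt u)/u$, and so to a convex function. Apply the triangle inequality for the corresponding Orlicz norm to $\sum|f_j|^2$.
\end{proof}

The next lemma spreads a concentrated function over a set of prescribed measure.

\begin{lem}\label{spread}
Let $|g|=\one_A$, where $A\subset\bT$ and $0<\mu(A)\le\tau\le1/16$. There are $\tau'\in[\tau,2\tau]$, a random function $G$ and a random set $B$ such that $|G|=1$ on $B$, $\norm G_1\le2\tau$, $\mu\{G\ne0\}\le2\tau$, and for every $E\subset\bZ$,
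\[ \bP(\mu(B)\ge\tau/2)\ge\tfrac12,\qquad \bE\norm{G-G\one_B}_2^2\le4\tau^2,\qquad \bE\norm{P_EG}_2^2=\tau'\frac{\norm{P_Eg}_2^2}{\norm g_2^2}. \]
\end{lem}

\begin{proof}
Let $N=\lceil\tau/\mu(A)\rceil$ and $\tau'=N\mu(A)$. Take independent uniform signs $\epsilon_i$ and points $y_i\in\bT$, for $i\le N$. Put
\[ G=\sum\epsilon_ig(\cdot-y_i),\qquad \nu=\sum\one_{A+y_i},\qquad B=\{\nu=1\}. \]
Then $|G|\le\nu$ and $\int\nu=\tau'$. Averaging over the signs gives the formula for $P_EG$, and also
\[ \bE\norm{G-G\one_B}_2^2=\bE\int_{\nu\ge2}\nu\le\bE\int\nu(\nu-1)\le4\tau^2 . \]
Since $\mu(B)=\tau'-\int_{\nu\ge2}\nu$, Markov's inequality gives the remaining claim.
\end{proof}

The last lemma is used only for Theorem \ref{M2}.

\begin{lem}\label{classical}
Let $r>2$. For large $N$ there is $E\subset\{1,\dots,N\}$ with $|E|=\lceil\sqrt N\rceil$ such that every $f$ with spectrum in $E$ and $\norm f_2\le1$ equals $f'+f''$, where $\norm{f'}_r\lesssim_r1$ and $\norm{f''}_2\lesssim_rN^{-1/8}$.
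\end{lem}

\begin{proof}
By \cite[Lemma 2.1]{BIK1}, for $1\le m\le N$ and $1\le\lambda\le\log(eN)$ there is a set $E\subset\{1,\dots,N\}$ of $m$ elements such that
\[ \norm{P_Eg}_2^2\lesssim_r\frac{\log(eN)}\lambda\norm g_{r/(r-1)}^2+\frac mNe^\lambda\norm g_2^2\qquad\text{for all }g\in L^2(\bT). \]
Take $m=\lceil\sqrt N\rceil$ and $\lambda=\frac14\log N$, and use duality.
\end{proof}

\section{Properties of a random large spectrum}\label{sec3}

\begin{prop}\label{T}
There are absolute constants $C_0,C_1$ and an absolute integer $t$ such that, for all large $n$, there is a set $T=-T\subset\bZ^n\setminus\{0\}$ with $|T|\le e^{C_0n}$ and the following properties.

(1) Some finite union of boxes $A\subset\bT^n$ satisfies $0<\mu(A)\le2^{-2n/3}$ and $\norm{\one_A-P_T\one_A}_2^2=o(\mu(A))$.

(2) If $B\subset T$ and $|B|\le\sqrt n$, then $|B|\le C_1(\rank B)^{4/3}$.

(3) If $Y\subset T+T$, then $X(Y)=\{x\in T:|(x+Y)\cap T|\ge t\}$ has rank at most $2|Y|$.
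\end{prop}

\begin{proof}
Let $Q=[0,1/2]^n$. Then $|\widehat{\one_Q}(x)|^2=2^{-n}p(x)$, where $p$ is the $n$-fold product of the probability distribution on $\bZ$ with mass $1/2$ at $0$ and $2/(\pi j)^2$ at each odd $j$. This distribution on $\bZ$ has finite entropy. Let $C_0$ be larger than its entropy, and put
\[ W=\{x\in\bZ^n\setminus\{0\}:p(x)\ge e^{-C_0n},\ \norm x_\infty\le n^2\}. \]
Then $W=-W$ and $|W|\le e^{C_0n}$. The law of large numbers and the bound $p\{\norm x_\infty>n^2\}\lesssim1/n$ give $p(W)=1-o(1)$.

Let $\theta>0$ be a sufficiently small absolute constant. In this proof, $c$ and $C$ are independent of $\theta$. Let $k=\lceil\theta^{-9/5}n\rceil$, choose $\alpha_1,\dots,\alpha_k\in\bT^n$ independently and uniformly, and define
\[ m(x)=\frac1k\sum_{i=1}^ke(x\cdot\alpha_i),\qquad T=\{x\in W:|m(x)|\ge\theta\}. \]
We show that each property holds with probability $1-o(1)$. By a \textit{phase} we mean a fourth root of unity. For each $x\in T$ there is a phase $\omega$ with $\re(\omega m(x))\ge\theta/2$.

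\medskip
\textit{Proof of (1).} Let $z_1,\dots,z_k$ be independent and uniform on the unit circle, and let $\mathcal E$ be the event $|k^{-1}\sum z_i|<\theta$. Under the probability density
\[ (1+4\theta^2)^{-k}\prod_i|1+2\theta z_i|^2, \]
the $z_i$ are independent with mean $2\theta/(1+4\theta^2)>\theta$. So $\mathcal E$ has probability $o(1)$ under this density.

Let $\sigma_s(z)$ be the elementary symmetric polynomial of degree $s$. The event $\mathcal E$ is invariant under a common rotation of the $z_i$, so the $\sigma_s$ are orthogonal on $\mathcal E$. The probability just considered therefore equals
\[ \sum_s\binom ks\frac{(4\theta^2)^s}{(1+4\theta^2)^k}\,\epsilon_s,\qquad\text{where }\ \epsilon_s=\binom ks^{-1}\bE\big(|\sigma_s|^2\one_{\mathcal E}\big). \]
At least half of the binomial weight lies on $s\le8\theta^2k$. We may thus fix such an $s$ with $\epsilon_s=o(1)$. Since $\theta^2k\le2\theta^{1/5}n$, we have, for small $\theta$,
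\[ \tau:=\binom ks2^{-n}\le\Big(\frac e{8\theta^2}\Big)^{8\theta^2k}2^{-n}\le2^{-2n/3}. \]

Put $G=\sum_{|I|=s}\one_{Q+\alpha_I}$, where $\alpha_I=\sum_{i\in I}\alpha_i$, and let $A=\{G\ge1\}$. Then $\mu(A)\le\int G=\tau$. For $x\neq0$, the variables $z_i=e(x\cdot\alpha_i)$ are independent and uniform, and $|\widehat G(x)|^2=2^{-n}p(x)|\sigma_s(z)|^2$. Hence
\[ \bE\norm{G-P_TG}_2^2\le\tau^2+\tau(1-p(W)+\epsilon_s)=o(\tau). \]
For $I\ne I'$, the point $\alpha_I-\alpha_{I'}$ is uniform, so $\bE\int G(G-1)\le\tau^2$. Both $G-\one_A$ and its square are at most $G(G-1)$. By Markov's inequality, with probability $1-o(1)$ the quantities $\norm{G-P_TG}_2^2$, $\norm{G-\one_A}_2^2$ and $\tau-\mu(A)$ are all $o(\tau)$. This proves (1).

\medskip
\textit{Proof of (2).} If (2) fails, then $T$ contains a set $B$ with $|B|\le\sqrt n$ which violates the inequality and is minimal under inclusion with this property. Fix any such minimal $B\subset W$, of rank $j\ge1$. By minimality, a subspace of dimension $j'<j$ contains at most $(j'/j)^{4/3}|B|$ points of $B$. Fix phases $\omega_x$, and put
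\[ F(\alpha)=\frac1{|B|}\sum_{x\in B}\re(\omega_xe(x\cdot\alpha)),\qquad r=\max\big(\lceil(\theta/4)^{3/4}j\rceil,\lceil8/\theta\rceil\big). \]
We claim that, if $C_1$ is large in terms of $\theta$, then
\begin{equation}\label{mgf}
\int2^{r(F-\theta/4)}\,d\mu\le2 .
\end{equation}
If $r=\lceil8/\theta\rceil$, this follows from $F\le1$ and Chebyshev's inequality, since $\norm F_2^2\le1/|B|\le1/C_1$.

Otherwise, the span of any $r-1$ points contains at most $\theta|B|/4$ points of $B$. Choose $x_1,\dots,x_r\in B$ independently and uniformly, and form the Riesz product
\[ Z(\alpha)=\prod_{l=1}^r\Big(1+\one_{\{x_l\notin\operatorname{span}(x_1,\dots,x_{l-1})\}}\re(\omega_{x_l}e(x_l\cdot\alpha))\Big). \]
The frequencies which occur are linearly independent, so $\int Z=1$. For fixed $\alpha$, each factor is nonnegative, and its expectation given the earlier points is at least $1+F(\alpha)-\theta/4$. Therefore $\int(1+F-\theta/4)_+^r\le1$. Since $2^y\le1+y$ on $[0,1]$, this proves \eqref{mgf}.

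If $\re(\omega_xm(x))\ge\theta/2$ for all $x\in B$, then $\sum_iF(\alpha_i)\ge k\theta/2$. By \eqref{mgf}, this has probability at most
\[ 2^k2^{-rk\theta/4}\le2^{-rk\theta/8}\le\exp(-c\theta^{-1/20}nj). \]
There are at most $e^{C_0nj}$ choices for the span of $B$. A point of this span is determined by $j$ suitable coordinates, so the span contains at most $(3n^2)^j$ points of $W$. Given the span, the number of choices of $B$ and the phases is at most $\sqrt n\,(4(3n^2)^j)^{\sqrt n}\le e^{nj}$. For small $\theta$, a union bound over all choices and all $j\ge1$ proves (2).

\medskip
\textit{Proof of (3).} Let $t=\lceil1/\theta\rceil$. By Hoeffding's inequality and a union bound, with probability $1-o(1)$,
\begin{equation}\label{bias}
|m(h)|\le C\theta^{9/10}\qquad\text{for all nonzero }h\in W+W+W+W .
\end{equation}
Suppose that \eqref{bias} holds and that (3) fails for a set $Y$ with $q$ elements. Then there are $x_1,\dots,x_q\in X(Y)$ which are linearly independent modulo the span of $Y$. In particular, $1\le q\le n$. For each $l$, choose $Y_l\subset Y$ with $|Y_l|=t$ and $x_l+Y_l\subset T$. For suitable phases, the functions $w_l(\alpha)=t^{-1}\sum_{h\in Y_l}\omega_{l,h}e(h\cdot\alpha)$ satisfy
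\begin{equation}\label{event}
\sum_{l,i}\re\big(e(x_l\cdot\alpha_i)w_l(\alpha_i)\big)\ge\frac{qk\theta}2,\qquad \sum_{l,i}|w_l(\alpha_i)|^2\le Cqk\theta^{9/10}.
\end{equation}
The second inequality follows by expanding the square and using \eqref{bias}.

Now fix $Y\subset W+W$, points $x_l\in W$ which are independent modulo its span, the sets $Y_l$, and the phases. Condition on all $e(h\cdot\alpha_i)$ with $h\in Y$. The $qk$ variables $e(x_l\cdot\alpha_i)$ remain independent and uniform. By Hoeffding's inequality, \eqref{event} has probability at most
\[ \exp(-cqk\theta^{11/10})\le\exp(-c\theta^{-7/10}nq). \]
The number of choices is at most $e^{3C_0nq}(4q)^{tq}\le e^{(3C_0+1)nq}$. For small $\theta$, a union bound proves (3).
\end{proof}

From now on, $T$ is a fixed set given by Proposition \ref{T}.

\begin{lem}\label{sumset}
There is an absolute integer $d\ge2$ such that, for large $n$, the set $T$ contains no sumset $U+V$ with $|U|=|V|=d$.
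\end{lem}

\begin{proof}
Let $t\le d\le\sqrt n$ and suppose that $U+V\subset T$. Translating $U$ and $V$ in opposite directions, we may assume that $0\in U$. Then $V\subset T$ and $U\subset T+T$. If $Y\subset U$ has $t$ elements, then $V\subset X(Y)$. Properties (2) and (3) give $d\le C_1(2t)^{4/3}$, so any larger $d$ works.
\end{proof}

\begin{prop}\label{small}
Let $\beta\ge1$, and let $n$ be large in terms of $\beta$. If $u$ is supported on at most $n^\beta$ points of $T$, then $\norm{f_u}_4\lesssim_\beta\norm u_2$.
\end{prop}

\begin{proof}
Put $\lambda=e^{-10\beta}$, define $L$ by $8e^{-L/16}=\lambda^2$, and let $\epsilon=L/\log n\le1$. Consider all pairs $(B,a)$, where $B=-B\subset T$, $|B|\le2n^\beta$, and $a$ is a nonnegative even sequence supported in $B$ with $\norm a_2=1$. Choose a pair which maximizes $\norm{f_a}_4^4|B|^{-\epsilon}$, and write
\[ K=\norm{f_a}_4^4,\qquad M=|B|,\qquad J=\rank B . \]
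By maximality, $a>0$ on $B$. If $u$ is supported on $M'\le n^\beta$ points of $T$, comparison with $|u|+|\tilde u|$ gives
\begin{equation}\label{max}
\norm{f_u}_4^4\le16K(2M'/M)^\epsilon\norm u_2^4\le16Ke^{\beta L}\norm u_2^4 .
\end{equation}
It therefore suffices to show that $K\lesssim1$.

The Lagrange equation for $a$ is $a*a*a=Ka$ on $B$. Put $w=a*a$, so that $\norm w_2^2=K$, and consider the matrix $H=(w(y-x))_{x,y\in B}$. It is symmetric with nonnegative entries, and it is positive semidefinite because
\[ \ip{Hv}v=\int f_a^2|f_v|^2 . \]
Since $Ha=Ka$, Schur's test gives $\norm H=K$. For every linear form $\ell$ on $\bR^n$ and every $x\in B$, symmetry gives
\[ H(\ell a)(x)=\sum_{y_1+y_2+y_3=x}\ell(y_3)a(y_1)a(y_2)a(y_3)=\frac K3\ell(x)a(x). \]
Thus \textit{$K/3$ is an eigenvalue of $H$ of multiplicity at least $J$.}

\medskip
\textit{Case 1: $M\le\sqrt n$.} By Proposition \ref{T} (2), $J\gtrsim M^{3/4}$. Let $r(h)=|B\cap(B-h)|$, and let $Y\subset B-B$ consist of the $q=\lceil\sqrt M\rceil$ differences with the largest $r(h)$. Put $X=B\cap X(Y)$. Properties (2) and (3) give $|X|\lesssim M^{2/3}$. Since $\sum_{h\in Y}r(h)\le tM+q|X|$, we have $r(h)\lesssim M^{2/3}$ for $h\notin Y$.

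Write $H=H_0+H_1+H_2$. Here $H_2$ contains the entries with $y-x\notin Y$, $H_1$ contains the remaining entries with $x\in X$, and $H_0$ contains the rest. The rank of $H_1$ is at most $|X|$, and the Hilbert--Schmidt norm of $H_2$ satisfies
\[ \norm{H_2}_{HS}^2=\sum_{h\notin Y}r(h)w(h)^2\lesssim M^{2/3}K . \]
Each row of $H_0$ has fewer than $t$ nonzero entries. By the Cauchy--Schwarz inequality,
\[ \norm{H_0v}_2^2\le t\sum_{x,h}w(h)^2|v(x+h)|^2\le tK\norm v_2^2 . \]

We may assume that $K\ge36t$. The kernel of $H_1$ meets the eigenspace of $K/3$ in a space of dimension at least $J-|X|$, and on this space $\norm{H_2v}_2\ge K\norm v_2/6$. Hence
\[ (J-|X|)K^2\lesssim M^{2/3}K . \]
If $M$ exceeds an absolute constant, then $J-|X|\ge M^{2/3}$ and $K\lesssim1$. Otherwise $K\le\norm{f_a}_\infty^2\le M\lesssim1$.

\medskip
\textit{Case 2: $M>\sqrt n$.} We show that this case does not occur. Property (2), applied to $\lfloor\sqrt n\rfloor$ points of $B$, gives $J\gtrsim n^{3/8}$.

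First we bound $a$ from below. For $y\in B$, let $a'$ be $a$ with the entries at $\pm y$ removed. By convexity and maximality,
\[ K-8Ka(y)^2\le\norm{f_{a'}}_4^4\le K(1-2/M)^\epsilon\le K(1-2\epsilon/M). \]
Therefore $a(y)^2\ge\epsilon/(4M)$.

Let $P=H/K$ and $R=n^{1/8}$. If $v$ is supported on at most $M/R$ points of $B$, then \eqref{max} gives
\[ \norm{Pv}_2^2\le\ip{Pv}v\le K^{-1/2}\norm{f_v}_4^2\le4(2/R)^{\epsilon/2}\norm v_2^2\le\lambda^2\norm v_2^2 . \]
Separating the $\lfloor M/R\rfloor$ largest entries of an arbitrary $v$, we obtain
\begin{equation}\label{nash}
\norm{Pv}_2\le\lambda\norm v_2+\sqrt{R/M}\,\norm v_1 .
\end{equation}
For $x\in B$ and $s\ge0$, the vector $P^s\one_{\{x\}}$ is nonnegative, and its inner product with $a$ is $a(x)$. Its $\ell^1$ norm is thus at most $2a(x)\sqrt{M/\epsilon}$. Iterating \eqref{nash} gives
\[ \norm{P^s\one_{\{x\}}}_2\le\lambda^s+4a(x)\sqrt{R/\epsilon}. \]
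Squaring and summing over $x$, we find that
\[ J9^{-s}\le\norm{P^s}_{HS}^2\le2M\lambda^{2s}+32R/\epsilon . \]
Take $s=\lceil(\log n)/20\rceil$. The left side is $\gtrsim n^{1/4}$, while the right side is at most $4+32n^{1/8}\log n$. This is a contradiction for large $n$.
\end{proof}

\section{Probabilistic estimate about subsets of $T$}\label{sec4}

\begin{prop}\label{model}
Fix $\beta\ge1$, let $n^{-\beta}\le\eta\le1$, and let $S$ be a random subset of $T$ of density $\eta$. With probability $1-o(1)$, for every $u$ supported in $S$ with $\norm u_2\le1$ there is $b$ supported in $T$ such that
\[ \norm b_2\le C\sqrt\eta,\qquad\norm{f_u-f_b}_4\lesssim_\beta1, \]
where $C$ is an absolute constant.
\end{prop}

Let $\delta=1/(1000d)$, with $d$ as in Lemma \ref{sumset}. In the next two lemmas, $N$ is a large real number with $N^\delta\ge\log|T|$. For $z\in\ell^2(T)$, define
\[ D(z)=\one_T\cdot(z*z*\tilde z). \]
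The derivative of the convex function $z\mapsto\norm{f_z}_4^4$ in the direction $v\in\ell^2(T)$ is $4\re\ip v{D(z)}$. We first approximate these gradients by a small family of vectors.

\begin{lem}\label{net}
Let $\gamma=N^{-1/2+10\delta}$. There is a family $\cD_N\subset\ell^2(T)$ with $|\cD_N|\le\exp(N^{1-5\delta})$ and the following property. If $z\in\ell^2(T)$, $\norm z_2\le4$ and $\norm z_1\le N^{1/2+2\delta}$, then some $D\in\cD_N$ satisfies
\[ \norm{D(z)-D}_2\lesssim(1+\norm{f_z}_4^2)(\norm{z^\flat}_2+N^{-\delta}),\qquad\text{where }z^\flat=z\one_{\{|z|<\gamma\}}. \]
\end{lem}

\begin{proof}
Let $\cD_N$ consist of all vectors
\begin{equation}\label{form}
\one_T\cdot(p_1*p_2*p_3-p_4*p_5-p_6*p_7-p_8*p_9),
\end{equation}
where each $p_i$ is supported on at most $N^{1-7\delta}$ points of $T\cup(T+T)$, and its entries have modulus at most $17$ and real and imaginary parts in $N^{-4}\bZ$. Then
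\[ \log|\cD_N|\lesssim N^{1-7\delta}\log(N|T|), \]
which gives the required cardinality.

\medskip
\textit{Sampling.} Put $z_1=z_2=z$, $z_3=\tilde z$ and $\kappa=\norm{f_z}_4^2$. Define random vectors $z_i'$, with all entries independent, as follows. If $|z_i(y)|\ge\gamma$, let $z_i'(y)=z_i(y)$. Otherwise let $z_i'(y)$ be $\gamma z_i(y)/|z_i(y)|$ with probability $|z_i(y)|/\gamma$, and $0$ with the remaining probability.

The expected size of the support of $z_i'$ is at most $\norm z_1/\gamma\le N^{1-8\delta}$. The errors $e_i=z_i'-z_i$ have mean zero, and
\[ \bE|e_i(y)|^2\le\sigma(y):=\gamma(|z^\flat(y)|+|z^\flat(-y)|),\qquad\norm\sigma_\infty\le2\gamma^2,\qquad\norm\sigma_1\le2N^{12\delta}. \]

\medskip
\textit{Popular differences.} Let $\pi(h)=\sum_y\sigma(y)\one_T(y+h)$. This function is supported in $T+T$. Let $Y$ consist of the $q=\lceil N^{50\delta}\rceil$ points of $T+T$ with the largest $\pi(h)$, or of all of $T+T$ if it has fewer points.

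By Lemma \ref{sumset}, at most $dq^d$ points $y$ satisfy $|(y+Y)\cap T|\ge d$. Hence every $\psi$ with $0\le\psi\le2\gamma^2\one_T$ satisfies
\begin{equation}\label{popular}
\sum_{h\in Y}\sum_y\psi(y)\one_T(y+h)\le d\norm\psi_1+2dq^{d+1}\gamma^2\lesssim\norm\psi_1+N^{-1/2}.
\end{equation}
Taking $\psi=\sigma$, we get
\begin{equation}\label{pi}
\sum_{h\in Y}\pi(h)\lesssim N^{12\delta},\qquad\pi(h)\lesssim N^{-38\delta}\quad\text{for }h\notin Y .
\end{equation}

\medskip
\textit{Error terms.} Let $W_i$ be the convolution of the two vectors $z_l$ with $l\ne i$. Then $\norm{W_i}_2=\kappa$ and $\norm{W_i}_\infty\le16$. Expanding the product, we have
\begin{equation}\label{expand}
z_1'*z_2'*z_3'=z_1*z_2*z_3+\sum_ie_i*(W_i\one_Y)+\mathcal R .
\end{equation}
The remainder $\mathcal R$ is a sum of seven terms $e_i*V$, where $V$ is one of $W_i\one_{Y^c}$, $e_l*z_m$, $e_l*e_m$, and $\{i,l,m\}=\{1,2,3\}$. In each case $V$ is independent of $e_i$, so
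\[ \bE\norm{\one_T\cdot(e_i*V)}_2^2\le\sum_h\pi(h)\,\bE|V(h)|^2 . \]
For $V=W_i\one_{Y^c}$, this is $\lesssim N^{-38\delta}\kappa^2$ by \eqref{pi}. In the other cases, $\bE|V|^2$ is bounded by $\sigma*|z_m|^2$ or by $\sigma*\sigma$. These functions have sum $\lesssim N^{24\delta}$ and maximum $\lesssim\gamma^2N^{12\delta}$. So \eqref{pi} gives a bound $\lesssim N^{-14\delta}+\gamma^2N^{24\delta}\lesssim N^{-14\delta}$.

By Markov's inequality, we can fix an outcome in which each $z_i'$ has at most $N^{1-7\delta}$ nonzero entries and $\norm{\one_T\mathcal R}_2\lesssim(1+\kappa)N^{-7\delta}$.

Write $e_i=z_i''-z_i^\flat$, where $z_i''=z_i'\one_{\{|z_i|<\gamma\}}$. Then \eqref{expand} becomes
\[ D(z)=\one_T\cdot\Big(z_1'*z_2'*z_3'-\sum_iz_i''*(W_i\one_Y)\Big)+\sum_i\one_T\cdot\big(z_i^\flat*(W_i\one_Y)\big)-\one_T\mathcal R . \]
Rounding the entries of its nine factors puts the first term in the form \eqref{form}, with an error $O(N^{-1})$ in $\ell^1$. For the second term, the Cauchy--Schwarz inequality and \eqref{popular} with $\psi=|z_i^\flat|^2$ give
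\[ \norm{\one_T\cdot(z_i^\flat*(W_i\one_Y))}_2\le\sum_{h\in Y}|W_i(h)|\,\norm{z_i^\flat\one_{T-h}}_2\lesssim\kappa(\norm{z^\flat}_2+N^{-1/4}).\qedhere \]
\end{proof}

For $\rho>0$, consider the compact convex set
\[ \cB(N,\rho)=\{b\in\ell^2(T):\norm b_\infty\le N^{-1/2},\ \norm b_2\le\rho,\ \norm b_1\le N^{1/2+\delta}\}. \]
For $\norm u_2\le1$, let $\rho_N(u)$ be the least integer multiple of $N^{-\delta}$ which is at least $\sqrt{2\eta}\norm u_2+2N^{-\delta}$. Note that $\rho_N(u)\le2$.

\begin{lem}\label{test}
With probability at least $1-1/N$, the following holds. For every $u\in\cB(N,1)$ supported in $S$ and every $D\in\cD_N$, there is $b\in\cB(N,\rho_N(u))$ with $\re\ip uD\le\re\ip bD$.
\end{lem}

\begin{proof}
Let $D\in\cD_N$, and let $\rho\in(0,2]$ be a multiple of $N^{-\delta}$. By duality, we can fix a decomposition $D=D_1+D_2+D_3$, not depending on $S$, such that
\[ \max_{b\in\cB(N,\rho)}\re\ip bD=N^{-1/2}\norm{D_1}_1+\rho\norm{D_2}_2+N^{1/2+\delta}\norm{D_3}_\infty . \]
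For $u\in\cB(N,1)$, the first and third terms bound $|\ip u{D_1}|$ and $|\ip u{D_3}|$. So it suffices to show that $|\ip uv|\le\rho_N(u)$ for each of the unit vectors $v=D_2/\norm{D_2}_2$ which arise. There are at most $2N^\delta\exp(N^{1-5\delta})$ of them.

Let $\lambda=N^{-1/2+\delta}$ and $v'=v\one_{\{|v|\le\lambda\}}$. Since $e^y\le1+2y$ on $[0,1]$,
\[ \bE\exp(\lambda^{-2}\norm{v'\one_S}_2^2)\le\exp(2\eta\lambda^{-2}). \]
Hence $\norm{v'\one_S}_2^2\le2\eta+N^{-2\delta}$, except with probability $\exp(-N^{1-4\delta})$. With probability at least $1-1/N$, this holds for all the vectors $v$. Since $\norm{v-v'}_1\le1/\lambda$, we then have
\[ |\ip uv|\le\norm u_2\norm{v'\one_S}_2+N^{-1/2}/\lambda\le\sqrt{2\eta}\norm u_2+2N^{-\delta}.\qedhere \]
\end{proof}

\begin{proof}[Proof of Proposition \ref{model}]
Let $M=n^{2\beta/\delta}$ and $N_j=M^{(1+\delta)^j}$ for $j\ge0$. For large $n$ we have $M^\delta\ge\log|T|$, and $M^{-\delta}=o(\eta)$. With probability $1-o(1)$, the conclusion of Lemma \ref{test} holds for all $N_j$. Fix such a set $S$.

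Arrange the entries of $u$ by decreasing modulus. The first $\lfloor M\rfloor$ entries contribute $O_\beta(1)$ in $L^4$, by Proposition \ref{small}. Let $u_j$ consist of the entries whose positions lie in $(N_j,N_{j+1}]$. Then $u_j\in\cB(N_j,1)$.

Split the indices $j$ into residue classes modulo an absolute constant $s$ with $(1+\delta)^s\ge10$. By the triangle inequality, it suffices to treat one class. After relabelling, we thus have a finite sum $u=\sum_{j\ge1}u_j$ with disjoint supports, where
\[ u_j\in\cB(N_j,1),\qquad N_1\ge M,\qquad N_{j+1}\ge N_j^{10}. \]

Put $\rho_j=\rho_{N_j}(u_j)$, $\cB_j=\cB(N_j,\rho_j)$ and $z_0=0$. Define successively
\[ z_j=z_{j-1}+u_j-b_j, \]
where $b_j\in\cB_j$ is chosen to minimize $\norm{f_{z_j}}_4$.

We check that Lemma \ref{net} applies to $z_j$ with $N=N_j$. The separation of the scales gives
\[ \sum_{i<j}(\norm{u_i}_1+\norm{b_i}_1)\le N_j^{1/10}. \]
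Thus $\norm{z_j}_1\le N_j^{1/2+2\delta}$. Bounding the cross terms by $\ell^1$--$\ell^\infty$ duality, we also get
\begin{equation}\label{bsum}
\Big\|\sum_{i\le j}b_i\Big\|_2^2\le\sum_i\rho_i^2+2\sum_iN_i^{1/10-1/2}\le4\eta+O(M^{-2\delta})\le5\eta .
\end{equation}
In particular, $\norm{z_j}_2\le4$. Let $\gamma=N_j^{-1/2+10\delta}$. Where $|z_j|<\gamma$, we have $|z_{j-1}|\le3\gamma$. Therefore
\[ \norm{z_j^\flat}_2\le\norm{u_j-b_j}_2+(3\gamma N_j^{1/10})^{1/2}\lesssim a_j:=\norm{u_j}_2+N_j^{-\delta}. \]

Let $D\in\cD_{N_j}$ be the approximation to $D(z_j)$ given by Lemma \ref{net}. By Lemma \ref{test}, there is $b\in\cB_j$ with $\re\ip{u_j-b}D\le0$. The minimality of $b_j$ gives $\re\ip{b-b_j}{D(z_j)}\le0$. Together with convexity, these two inequalities yield
\begin{align*}
\norm{f_{z_j}}_4^4-\norm{f_{z_{j-1}}}_4^4&\le4\re\ip{u_j-b_j}{D(z_j)}\\
&\le4\re\ip{u_j-b}{D(z_j)-D}\lesssim(1+\norm{f_{z_j}}_4^2)\,a_j^2 .
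\end{align*}
Let $\kappa=\max_j\norm{f_{z_j}}_4^2$. Since $\sum a_j^2\lesssim1$, summation gives $\kappa^2\lesssim1+\kappa$, and so $\kappa\lesssim1$. By \eqref{bsum}, the vector $\sum b_j$ has the required properties.
\end{proof}

\section{Existence of $\Lambda(\Phi)$-sets}\label{sec5}

\begin{proof}[Proof of Theorem \ref{M4}]
Let $T$ and $A$ be as in Proposition \ref{T}. For a large integer $L$, put $v=(1,L,\dots,L^{n-1})$. The map $x\mapsto x\cdot v$ is injective on $T+T$. Hence the substitution $f(\xi)\mapsto f(yv)$, $y\in\bT$, preserves the $L^2$ and $L^4$ norms of polynomials with spectrum in $T$.

Let $A_n=\{y\in\bT:yv\in A\}$. As $L\to\infty$, the distribution of $yv$ converges weakly to Haar measure on $\bT^n$, as one sees from its Fourier coefficients. The boundary of $A$ is null, so
\[ \mu(A_n)\to\mu(A),\qquad \widehat{\one_{A_n}}(x\cdot v)\to\widehat{\one_A}(x)\quad\text{for each }x\in T. \]
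Fix $L$ large enough in terms of $n$. Put $T_n=\{m_n+x\cdot v:x\in T\}$ and $g_n(y)=e(m_ny)\one_{A_n}(y)$, with integers $m_n$ chosen so that the $T_n$ lie in distinct blocks. Then $0<\mu(A_n)\le2^{-n/2}$, (1) holds, and \eqref{decomp} follows from Proposition \ref{model}.

Finally, $\norm{P_Sg_n}_2^2$ has mean $(1-o(1))\eta\mu(A_n)$. Its variance is at most $\eta\sum|\widehat{g_n}|^4\le\eta\mu(A_n)^3$. Since $\mu(A_n)/\eta\to0$, Chebyshev's inequality completes the proof of (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{M1}]
The hypothesis on $\varphi$ implies that $\varphi(u)$ is bounded by a power of $\log u$ for large $u$. Put
\[ n_j=2^j,\qquad\eta_j=\frac1{4C_*^2\varphi(2^{n_j})}. \]
Then $\eta_j\ge n_j^{-\beta}$ for some fixed $\beta$ and all large $j$. For $j\ge j_0$, with $j_0$ large, choose $S_j\subset T_{n_j}$ satisfying Theorem \ref{M4} (2) with $\eta=\eta_j$. Let $S=\bigcup S_j$.

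We first show that $S$ is a $\Lambda(2)$-set. Let $f=\sum f_j$ be a polynomial with $\norm f_2=1$, where $f_j$ has spectrum in $S_j$. Decompose each $f_j$ by \eqref{decomp}, and put $f'=\sum f_j'$ and $h=\sum f_j''$. Lemma \ref{LP} for $L^4$ and orthogonality give
\begin{equation}\label{glue}
\norm{f'}_4\lesssim1,\qquad\norm h_2^2\le\sum_j\varphi(2^{n_j})\norm{f_j''}_2^2\le\frac14 .
\end{equation}
By H\"older's inequality,
\begin{equation}\label{L2}
\frac12\le|\ip f{f'}|\le\norm f_{4/3}\norm{f'}_4\lesssim\norm f_1^{1/2}.
\end{equation}
So $S$ is a $\Lambda(2)$-set.

To see that $S$ is a $\Lambda(\Phi_1)$-set, it remains to prove that $\norm h_{\Phi_1}\lesssim1$, because $\norm{f'}_{\Phi_1}\lesssim\norm{f'}_4$. Let $R_j=e^{C_*n_j}$ and $\varphi_j=\varphi(R_j)$ for $j\ge j_0$, and let $R_{j_0-1}=\varphi_{j_0-1}=0$. Then $\varphi_j\lesssim\varphi(2^{n_j})$. Since $\norm{f_i''}_\infty\le|T_{n_i}|^{1/2}$, we have $|\sum_{i<j}f_i''|\le R_{j-1}/2$. Hence $|h|\le2|\sum_{i\ge j}f_i''|$ wherever $|h|>R_{j-1}$. By \eqref{glue},
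\[ \int|h|^2\varphi(|h|)\le\sum_j(\varphi_j-\varphi_{j-1})\int_{|h|>R_{j-1}}|h|^2\le4\sum_i\varphi_i\norm{f_i''}_2^2\lesssim1 . \]
As $\Phi_1(u)\lesssim1+u^2\varphi(u)$, this gives $\norm h_{\Phi_1}\lesssim1$.

Now suppose that $S$ is a $\Lambda(\Phi_2)$-set. Given a large $u$, define $\tau$ by $1/\tau=u^2\varphi(u)$. Let $j$ be the least index with $2^{-n_j/2}\le\tau$. Then $2^{n_j}\le\tau^{-4}\le u^{16}$, so $\eta_j\gtrsim1/\varphi(u)$. Apply Lemma \ref{spread} to $g_{n_j}$. For some outcome,
\[ \norm{P_{S_j}(G\one_B)}_2\ge\sqrt{\eta_j\tau/2}-2\tau . \]
On the other hand, \eqref{jensen} shows that every $f$ with spectrum in $S_j$ and $\norm f_2=1$ satisfies
\[ |\ip f{G\one_B}|\le\int_B|f|\lesssim\tau\Phi_2^{-1}(1/\tau). \]
Since $\Phi_2^{-1}(1/\tau)\ge1$, the last two estimates give
\[ \Phi_2^{-1}(u^2\varphi(u))\gtrsim\sqrt{\eta_j/\tau}\gtrsim u . \]
Thus $\Phi_2(cu)\le u^2\varphi(u)$ for some $c>0$ and all large $u$. It follows that $\Phi_2(u)\lesssim\Phi_1(u)$ for $u\ge1$, so \eqref{sup} fails.
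\end{proof}

\begin{proof}[Proof of Theorem \ref{M2}]
If $\Phi_1(u)/u^2$ is bounded at infinity, apply Theorem \ref{M1}. We may therefore assume that $\Phi_1(u)/u^2\to\infty$. For a finite $E\subset\bZ$, let $K(E)$ be the maximum of $\norm f_{\Phi_1}$ over all $f$ with spectrum in $E$ and $\norm f_2\le1$.

We claim that there is a constant $C$ with the following property. For every $\epsilon>0$, there are finite sets $E$ with arbitrarily large $K(E)$ for which every such $f$ satisfies
\begin{equation}\label{soft}
f=f'+f'',\qquad\norm{f'}_{\Phi_1}\le C,\qquad\norm{f''}_2\le\epsilon .
\end{equation}
If $\Phi_1(u)\lesssim u^4$ at infinity, take $E\subset T_n$ from Theorem \ref{M4} (2), with $\beta=1$ and a fixed $\eta\le(\epsilon/C_*)^2$. Then \eqref{soft} holds. With $\tau=\mu(A_n)$, inequality \eqref{jensen} gives
\[ \sqrt{\eta\tau/2}\le K(E)\,\tau\Phi_1^{-1}(1/\tau), \]
so $K(E)\to\infty$ as $n\to\infty$. Otherwise, choose $r>2$ with $\Phi_1(u)\lesssim u^r$ at infinity, and take $E$ from Lemma \ref{classical}. Testing $\sum_{x\in E}e(x\xi)$ on $|\xi|\le1/(10N)$ gives $K(E)\gtrsim N^{1/4}/\Phi_1^{-1}(N)$, which is unbounded. This proves the claim.

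Property \eqref{soft} passes to subsets, and removing one point decreases $K(E)$ by at most $\norm1_{\Phi_1}$. So there are sets $E_j$ satisfying \eqref{soft} with $\epsilon=1/j$, and with
\[ C+2\le K(E_j)\le C+2+\norm1_{\Phi_1}. \]
Translate them into distinct blocks, and let $S$ be their union. By Lemma \ref{LP}, $\norm f_{\Phi_1}\lesssim\norm f_2$ for $f$ with spectrum in $S$. Since $\Phi_1(u)/u^2\to\infty$, the functions $|f|^2/\norm f_2^2$ are uniformly integrable, and hence $\norm f_2\lesssim\norm f_1$. Thus $S$ is a $\Lambda(\Phi_1)$-set.

Let $f_j$ attain $K(E_j)$, and fix $v>0$. By \eqref{soft}, $\norm{\min(|f_j|,v)}_{\Phi_1}\le C+o(1)$ as $j\to\infty$. Hence $\int_{|f_j|>v}\Phi_1(|f_j|)\ge1$ for large $j$. If $S$ were a $\Lambda(\Phi_2)$-set, we would have $\norm{f_j}_{\Phi_2}\le K$ for some $K$ and all $j$. This would give
\[ 1\le\sup_{u>v}\frac{\Phi_1(u)}{\Phi_2(u/K)}\qquad\text{for every }v, \]
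which is impossible when $\Phi_1\in\Delta_2$ and $\Phi_2/\Phi_1\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{M3}]
Fix an integer $R\ge4C_*^2$, and colour the points of $T_n$ independently and uniformly with $R$ colours. For large $n$, there is a colouring in which every class satisfies \eqref{decomp} with $\eta=1/R$ and $\beta=1$. Let $E_i$ be the union over these $n$ of the $i$-th classes. As in \eqref{glue} and \eqref{L2}, each $E_i$ is a $\Lambda(2)$-set.

We show that $E=\bigcup E_i=\bigcup T_n$ is not a $\Lambda(p)$-set. It suffices to consider $0<p\le1$. Fix $0<\tau\le1/16$. By Lemma \ref{spread} and Theorem \ref{M4} (1), there are functions $G_n$ with $\norm{G_n-P_{T_n}G_n}_2\to0$ and
\[ \mu\{|G_n|=1\}\ge\tau/2,\qquad\mu\{G_n\ne0\}\le2\tau,\qquad\norm{G_n}_1\le2\tau . \]
Then $\int|G_n|^p\ge\tau/2$, and $\int|G_n|^{p/2}\le2\tau$ by H\"older's inequality. For large $n$, the polynomial $f=P_{T_n}G_n$ therefore satisfies $\norm f_p\gtrsim_p\tau^{-1/p}\norm f_{p/2}$. Since $\tau$ is arbitrarily small, $E$ is not a $\Lambda(p)$-set.

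Finally, let $0<p\le2$, and let $i$ be the least index for which $E_1\cup\dots\cup E_i$ is not a $\Lambda(p)$-set. Then $E_1\cup\dots\cup E_{i-1}$ and $E_i$ are the two required sets.
\end{proof}

\end{document}
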